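\documentclass[11pt,reqno]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\Lk}{Lk}

\title{The threshold for freeness of random fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65; Secondary 05C80, 20P05, 57M07}
\keywords{Random complex, random group, filling disc, number of ends, Grushko decomposition.}

\begin{document}

\begin{abstract}
We show that the fundamental group of the Linial--Meshulam random $2$-complex $Y(n,p)$ stops being free at $p=\gamma_2/n$, where $\gamma_2=2.455\ldots$ is the collapsibility constant. This closes the gap between the constants $2.455\ldots$ and $2.753\ldots$ in a theorem of Newman. Just above the threshold, the group contains a one-ended subgroup, so it is not even virtually free. We also compute the asymptotic rank of the free part of its Grushko decomposition, which jumps at the threshold. The same results hold for random triangular groups. They derive from a deterministic theorem, in which filling discs are used to control the level sets of the distance function on the universal cover.
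\end{abstract}

\maketitle

\section{Introduction}

The random complex $Y(n,p)$ of Linial and Meshulam \cite{LM} is obtained from the complete graph on $n$ vertices by filling each triangle independently with probability $p$. Its fundamental group is free for $p=0$ and trivial for $p=1$, and a basic problem in stochastic topology is to locate the transitions in between. The group becomes trivial at $p=n^{-1/2+o(1)}$ by Babson--Hoffman--Kahle \cite{BHK}, and it acquires property (T) at $p\sim 2\log n/n$ by Hoffman--Kahle--Paquette \cite{HKP}. This paper concerns the first transition: when does the group stop being free? As usual, a property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $n\to\infty$.

Cohen--Costa--Farber--Kappeler \cite{CCFK} proved that the group is a.a.s.\ free if $np\to 0$, and Costa--Farber \cite{CF1} that it is a.a.s.\ not free if $np\to c>3$. Two thresholds lie between these regimes. The first one is at $p=\gamma_2/n$, where
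\[
	\gamma_2:=\min_{\mu>0}\frac{\mu}{(1-e^{-\mu})^2}=2.455\ldots
\]
There, the complex ceases to collapse onto a graph, apart from a few boundaries of tetrahedra \cite{ALLM,AL2}. The second one is at $p=c_2/n$, with $c_2=2.753\ldots$, where the second Betti number becomes of order $n^2$ \cite{AL1,LP}. To our knowledge, the best result on freeness is the following.

\begin{theorem}[Newman \cite{Newman}] \label{th:Newman}
	Suppose that $np\to c\in(0,\infty)$. The group $\pi_1(Y(n,p))$ is a.a.s.\ free if $c<\gamma_2$, and a.a.s.\ not free if $c>c_2$.
\end{theorem}

This leaves open the range $\gamma_2<c<c_2$. In this range, the second homology no longer provides an obstruction. The failure of collapsibility does not provide one either, since a complex which does not collapse may well be contractible.

Our main theorem settles the question, and measures how far the group is from being free.

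\begin{definition}
	By Grushko's theorem, a finitely generated group decomposes as a free product $G=G_1*\cdots*G_s*F_r$, where $F_r$ is free of rank $r$ and each $G_i$ is nontrivial, freely indecomposable and not infinite cyclic. The integer $r=r(G)$ depends only on $G$. We call it the \emph{free rank} of $G$.
\end{definition}

For $c>0$, let $q=q(c)$ be the largest solution in $[0,1]$ of $q=1-e^{-cq^2}$. Thus, $q=0$ if $c<\gamma_2$ and $q>0$ if $c>\gamma_2$. Set
\[
	\rho(c):=(1-q)(1+cq^2)-\frac c3\,(1-q^3).
\]

\begin{theorem} \label{th:main}
	Suppose that $np\to c\in(0,\infty)$ with $c\neq\gamma_2$, and let $G=\pi_1(Y(n,p))$.
	\begin{enumerate}
		\item If $c>\gamma_2$, then a.a.s.\ $G$ contains a finitely generated subgroup with exactly one end. In particular, $G$ is not virtually free.
		\item The ratio $r(G)/\binom n2$ converges in probability to $\rho(c)$.
	\end{enumerate}
\end{theorem}

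Hence, the sharp threshold for freeness is $\gamma_2/n$. The transition is discontinuous, as $\rho$ drops from $0.181\ldots$ to $0.123\ldots$ at $\gamma_2$. By contrast, the normalised first Betti number converges to $\max\{1-c/3,\rho(c)\}$, see \cite{LP}, which equals $1-c/3$ for all $c\leq c_2$. We make no claim about the critical case $c=\gamma_2$.

\medskip

The same question arises for random groups. The \emph{random triangular group} $\Gamma(n,p)$ has $n$ generators, and each cyclically reduced word of length three is a relator independently with probability $p$. This is the binomial version of a model of \.Zuk \cite{Zuk}. Antoniuk--\L uczak--\'Swi\k{a}tkowski \cite{ALS} showed that $\Gamma(n,p)$ is a.a.s.\ free if $n^2p$ is a small constant, and not free if it is a large constant. We determine the exact threshold.

\begin{theorem} \label{th:triangular}
	Suppose that $24n^2p\to c\in(0,\infty)$ with $c\neq\gamma_2$. If $c<\gamma_2$, then $\Gamma(n,p)$ is a.a.s.\ free. If $c>\gamma_2$, then a.a.s.\ it contains a finitely generated subgroup with exactly one end. In both cases, $r(\Gamma(n,p))/n$ converges in probability to $\rho(c)$.
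\end{theorem}

The idea of testing freeness with filling discs comes from the study of positive scalar curvature. Building on Gromov--Lawson \cite{GL} and Ramachandran--Wolfson \cite{RW}, Balacheff--Gil Moreno de Mora Sard\`a--Sabourau \cite{BGS} obtained a decomposition theorem for $3$-manifolds from an assumption on filling discs in the universal cover alone. In \cite[Section 5]{BGS}, two points of a level set of the distance function are joined to the centre by geodesics, and the resulting closed curve is filled by a disc. The disc controls the components of the level set, and these control the number of ends of finitely generated subgroups. Our argument has a similar outline, with the opposite outcome. In their setting, the components are small and no subgroup is one-ended. In ours, the filling discs show that suitable pieces of the universal cover stay connected when a level set sweeps through them.

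As in \cite{BGS}, the argument gives a general statement in which the original hypothesis, here randomness, plays no role. It requires some terminology.

\begin{definition}
	A \emph{triangle complex} $X$ is a CW complex of dimension at most two whose $2$-cells, or \emph{faces}, are attached along closed edge paths of length three. Each face has three \emph{sides} and three \emph{corners}. We identify a set of faces $Z$ with the subcomplex it spans, and write $\abs Z$ for its number of faces.
	\begin{enumerate}
		\item The \emph{degree} of an edge in $Z$ is the number of sides of faces of $Z$ lying on it. The set $Z$ is a \emph{core} if no edge has degree one in $Z$. Every finite $Z$ contains a largest core, $\core(Z)$, obtained by repeatedly removing a face with an edge of degree one.
		\item The \emph{incidence graph} $I(X)$ has a node for each edge and each face of $X$, and an arc for each side, joining its face to its edge. Balls in $I(X)$ are understood as induced subgraphs.
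		\item The \emph{link} $\Lk(v,Z)$ has a node for each end at $v$ of an edge of $Z$, and an arc for each corner at $v$ of a face of $Z$. Splitting each vertex $v$ of $Z$ into one vertex for each component of $\Lk(v,Z)$ gives a complex $\hat Z$, with a natural map $\hat Z\to X$.
		\item The complex $X$ is \emph{$K$-isoperimetric} if every contractible closed edge path of length $m$ bounds a (singular) disc with at most $Km$ faces.
	\end{enumerate}
\end{definition}

\begin{theorem} \label{th:general}
	For every integer $K\geq1$, there is an integer $\ell$ with the following property. Let $\Delta,M\geq1$ be integers and $R=2(K+1)\ell+2M+2$. Let $X$ be a finite connected $K$-isoperimetric triangle complex. Let $Z_0$ be a set of faces such that, for every $\sigma\in Z_0$,
	\begin{itemize}
		\item the ball of radius $R$ around $\sigma$ in $I(X)$ is a tree;
		\item the ball of radius $2\ell+2$ around $\sigma$ in $I(X)$ contains at most $\Delta$ faces.
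	\end{itemize}
	Then there is a subset $B\subset Z_0$ with $\abs B\leq 3\Delta\abs{Z_0}/M$ such that $Z=\core(Z_0-B)$ satisfies:
	\begin{enumerate}
		\item the complex $\hat Z$ has at most $3\abs{Z_0}/M$ vertices;
		\item for every component $Q$ of $\hat Z$, the image of $\pi_1(Q)$ in $\pi_1(X)$ has exactly one end.
	\end{enumerate}
\end{theorem}

The way we deduce one-endedness from the connectedness of links goes back to the Morse theory of Bestvina--Brady \cite{BB} and to the criterion of Brady--McCammond--Meier \cite{BMM} for CAT(0) complexes. Simplifying a complex along separating subsets of its links is in the tradition of Whitehead's cut vertex lemma; see \cite{Stallings}. Here, no curvature assumption is made, and the point is the bound on the number of discarded faces.

The set $B$ depends on the complex in an uncontrolled way, and $Z$ could a priori be empty. So we also prove that, above $\gamma_2$, the core of a random complex is almost unaffected by the removal of an \emph{arbitrary} small proportion of the faces; see Proposition \ref{pr:stability}. This strengthens the two-dimensional case of the non-collapsibility theorem of Aronshtam--Linial \cite{AL2}.

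\medskip

In Section \ref{se:discs}, we use filling discs to describe the level sets near a face of $Z_0$. In Section \ref{se:ends}, we deduce Theorem \ref{th:general}. In Section \ref{se:random}, we review the local structure of the two random models and check that they are isoperimetric. Section \ref{se:stability} is devoted to the stability of the core. Theorems \ref{th:main} and \ref{th:triangular} are proved in Section \ref{se:proof}.

\section{Filling discs and level sets} \label{se:discs}

Let $X$ be a finite connected $K$-isoperimetric triangle complex, and let $\tilde X$ be its universal cover. Give length one to each edge. The $1$-skeleton of $\tilde X$ is Gromov hyperbolic, with a constant depending only on $K$; see \cite[Theorem III.H.2.9]{BH}. Hence, there is an integer $h=h(K)\geq1$ with the following property. If two geodesics start at the same vertex $o$ and end at distance at most $2$ from each other, then two points on them at the same distance from $o$ are at distance at most $h$. Set
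\[
	\ell:=3h+4.
\]

Let $\Delta$, $M$, $R$ and $Z_0$ be as in Theorem \ref{th:general}. We call \emph{regular} the faces of $Z_0$ and their lifts to $\tilde X$. Since $I(\tilde X)\to I(X)$ is a covering, the ball of radius $R$ around a regular face of $\tilde X$ is also a tree.

We first show that a short curve which touches a regular face bounds an embedded disc without interior vertices.

\begin{lemma} \label{le:disc}
	Let $\lambda$ be a simple closed edge path in $\tilde X$ of length at most $\ell$, one of whose edges lies on a regular face. Then $\lambda$ has length at least $3$. Moreover, for every vertex $v$ of $\lambda$, the two edges of $\lambda$ at $v$ are joined in $\Lk(v,\tilde X)$ by a path of length at most $\ell$, all of whose nodes are edges from $v$ to other vertices of $\lambda$.
\end{lemma}

\begin{proof}
	Let $A$ be a smallest set of faces with $\partial A=\lambda$ modulo $2$. Then $\abs A\leq K\ell$. The only nonzero cycle modulo $2$ contained in $\lambda$ is $\lambda$ itself. So, if $A$ were the union of two nonempty sets with no common edge, one of them would have boundary $\lambda$. By minimality, the graph $I(A)$ is therefore connected. It lies within distance $2K\ell+1\leq R$ of a regular face, so it is a tree.

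	Glue abstract triangles along their sides according to this tree. Each new triangle is attached along one edge and brings one new vertex. We obtain a simplicial complex $P$ and a map $P\to\tilde X$ with image $A$, which is injective on the set of edges and on the set of faces.

	The link of each vertex of $P$ is a tree with at least one arc, so it has at least two leaves. A leaf is an end of an edge of degree one in $A$, and such an edge belongs to $\lambda$. But $\lambda$ has exactly two ends of edges at each of its vertices. Consequently, the vertices of $P$ are mapped bijectively to the vertices of $\lambda$, and the link of each of them is a path joining the two edges of $\lambda$. Both assertions follow.
\end{proof}

In particular, no edge of a regular face of $\tilde X$ is a loop.

Fix a vertex $o$ of $\tilde X$. Enumerate the vertices $v_1=o,v_2,v_3,\dots$ of $\tilde X$ so that $d(o,v_i)$ is nondecreasing. For $v=v_i$, let $D(v)$ be the set of nodes of $\Lk(v,\tilde X)$ whose edge leads to a vertex $v_j$ with $j<i$. This is the part of the link which the level sets have already swept when they reach $v$.

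\begin{proposition} \label{pr:level}
	Suppose that $a\in D(v)$ lies on a regular face. Then every $b\in D(v)$ is joined to $a$ by a path of length at most $\ell$ in $\Lk(v,\tilde X)$, all of whose nodes belong to $D(v)$.
\end{proposition}

\begin{proof}
	Assume $b\neq a$, and let $u$ and $w$ be the other endpoints of $a$ and $b$. By Lemma \ref{le:disc}, these two edges do not form a closed path, so $u\neq w$. Let $t=d(o,v)$. The vertices $u$ and $w$ are at distance $t-1$ or $t$ from $o$. Join them to $o$ by geodesics.

	If $t\leq h+1$, go from $u$ to $w$ through $o$ along these geodesics. Otherwise, follow both geodesics down to the distance $t-1-h$ from $o$, and connect the two vertices so obtained by a path of length at most $h$. In both cases, we get a path from $u$ to $w$ of length at most $3h+2$, whose vertices other than $u$ and $w$ are at distance at most $t-1$ from $o$.

	Extract from it a simple path from $u$ to $w$, and close it up with $a$ and $b$. This gives a simple closed path $\lambda$ of length at most $\ell$. Every vertex of $\lambda$ other than $v$ precedes $v$ in the enumeration. We conclude by Lemma \ref{le:disc}.
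\end{proof}

\section{Level sets and number of ends} \label{se:ends}

Proposition \ref{pr:level} suggests the following notions.

\begin{definition}
	Let $Z\subset Z_0$ be a core and $v$ be a vertex of $Z$. A \emph{patch} at $v$ is a set $D$ of nodes of $\Lk(v,X)$ which contains a node $a$ of $\Lk(v,Z)$, and in which every node is joined to $a$ by a path of length at most $\ell$ with all its nodes in $D$. A patch $D$ is a \emph{cut} if, for some component $\Lambda$ of $\Lk(v,Z)$, the graph $\Lambda-D$ has at least two components.
\end{definition}

Here, $\Lambda-D$ is obtained by deleting the nodes of $D$ and the arcs incident to them.

\begin{lemma} \label{le:large}
	Let $Z\subset Z_0$ be a core and $\Lambda$ be a component of $\Lk(v,Z)$. Then $\Lambda$ has at least $M$ arcs. If $D$ is a patch at $v$, then $\Lambda-D$ is nonempty and each of its components has at least $M$ arcs.
\end{lemma}

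\begin{proof}
	A corner is a pair of sides of a face. Thus, a simple path of length $m$ in a link defines a walk of length $2m$ without backtracking in $I(X)$, and a cycle in a link defines a closed walk without backtracking. The latter cannot stay within distance $R$ of a regular face.

	Since $Z$ is a core, every node of $\Lambda$ has degree at least two, so $\Lambda$ contains a cycle. By the previous observation, $\Lambda$ has at least $M$ arcs and its nodes cannot all lie in $D$.

	Let $C$ be a component of $\Lambda-D$. If $\Lambda$ avoids $D$, then $C=\Lambda$ and we are done. Otherwise, $C$ is adjacent to $D$. Either $C$ contains a cycle, or it is a tree and at least two arcs join it to $D$. As $D$ is connected, the subgraph of $\Lk(v,X)$ induced on $C\cup D$ contains a cycle in both cases. If $C$ had fewer than $M$ arcs, all the nodes of this cycle would be within distance $\ell+M$ of $a$. The corresponding closed walk would stay within distance $2(\ell+M)+2\leq R$ of a regular face containing $a$, which is impossible.
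\end{proof}

Since a cut produces two large pieces, only few cuts can be performed in succession.

\begin{lemma} \label{le:nocut}
	There is a subset $B\subset Z_0$ with $\abs B\leq3\Delta\abs{Z_0}/M$ such that $\core(Z_0-B)$ has no cut.
\end{lemma}

\begin{proof}
	For $Z\subset Z_0$, define
	\[
		\Phi(Z):=\sum_\Lambda\max\{\abs\Lambda-M,0\},
	\]
	where $\Lambda$ runs over the components of all the links of $Z$ and $\abs\Lambda$ is the number of arcs. We have $0\leq\Phi(Z)\leq3\abs Z$, and $\Phi$ does not increase when faces are removed.

	Start with $Z=\core(Z_0)$ and $B=\emptyset$. If $Z$ has a cut $D$, move from $Z$ to $B$ all the faces with a side on an edge of $D$, and replace $Z$ with its largest core. The faces added to $B$ lie within distance $2\ell+2$ of a regular face, so there are at most $\Delta$ of them.

	In this operation, some component $\Lambda$ is replaced with a subgraph of $\Lambda-D$, and the latter has $j\geq2$ components. By Lemma \ref{le:large}, the contribution $\abs\Lambda-M$ of $\Lambda$ to $\Phi$ becomes at most $\abs\Lambda-jM$. Hence, $\Phi$ drops by at least $M$, and the procedure stops after at most $3\abs{Z_0}/M$ steps. The final set is $\core(Z_0-B)$.
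\end{proof}

Recall that if a group acts freely and cocompactly on a connected locally finite complex, then the group and the complex have the same number of ends.

\begin{proof}[Proof of Theorem \ref{th:general}]
	Let $B$ be given by Lemma \ref{le:nocut} and $Z=\core(Z_0-B)$. The links of $Z$ have $3\abs Z$ arcs in total, so (1) follows from Lemma \ref{le:large}.

	Let $Q$ be a component of $\hat Z$ and $H$ be the image of $\pi_1(Q)$ in $\pi_1(X)$. Let $\bar Q$ be the cover of $Q$ corresponding to the kernel of $\pi_1(Q)\to H$. The map $Q\to X$ lifts to an $H$-equivariant map $\bar Q\to\tilde X$. It is finite-to-one on vertices, since $H$ acts freely on $\tilde X$ and $Q$ is finite. Let $\bar Q_i$ be the subgraph of the $1$-skeleton of $\bar Q$ obtained by deleting the vertices lying over $v_1,\dots,v_i$. To prove that $\bar Q$, and so $H$, has exactly one end, it suffices to show that every $\bar Q_i$ is nonempty and connected.

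	This is clear for $i=0$. Suppose it holds for $\bar Q_{i-1}$, and let $x$ be a vertex over $v_i$. Denote by $v$ the projection of $v_i$ to $X$, and identify $\Lk(v_i,\tilde X)$ with $\Lk(v,X)$. The link of $x$ is then a component $\Lambda$ of $\Lk(v,Z)$. No neighbour of $x$ lies over $v_i$, because regular faces of $\tilde X$ have no loops. So the edges of $\bar Q_{i-1}$ at $x$ are the nodes of $\Lambda-D(v_i)$, and they all lead to $\bar Q_i$.

	We claim that $\Lambda-D(v_i)$ is nonempty and connected. This is obvious if $D(v_i)$ avoids $\Lambda$. Otherwise, $D(v_i)$ is a patch by Proposition \ref{pr:level}, and the claim follows from Lemma \ref{le:large} and the absence of cuts.

	In particular, $x$ has a neighbour in $\bar Q_i$. Furthermore, each arc of $\Lambda-D(v_i)$ is a corner at $x$ of a face whose opposite side is an edge of $\bar Q_i$. Hence, any two neighbours of $x$ in $\bar Q_{i-1}$ are joined by a path of $\bar Q_i$. Since this holds for every $x$ over $v_i$, the graph $\bar Q_i$ is nonempty and connected.
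\end{proof}

\section{Local structure and filling discs of random complexes} \label{se:random}

From now on, we fix $c>0$ and denote by $X$ one of the following random complexes:
\begin{itemize}
	\item the complex $Y(n,p)$ with $np\to c$ (the \emph{simplicial model});
	\item the presentation complex of $\Gamma(n,p)$ with $24n^2p\to c$ (the \emph{triangular model}).
\end{itemize}
Let $N$ be the number of edges of $X$, that is, $\binom n2$ or $n$. There are $o(N)$ vertices, and the number $f$ of faces satisfies $f/N\to c/3$ in probability. Set $P=n$ in the simplicial model and $P=24n^2$ in the triangular model. Each edge lies on at most $P$ potential faces, and $Pp\to c$.

\begin{proposition} \label{pr:isoperimetric}
	There is a constant $K$ such that $X$ is a.a.s.\ $K$-isoperimetric.
\end{proposition}

\begin{proof}
	For the simplicial model, this is a special case of the following theorem of Babson--Hoffman--Kahle \cite{BHK}; see also \cite{CF2}. For every $\varepsilon>0$, there is a constant $K$, depending only on $\varepsilon$, such that $Y(n,p)$ is a.a.s.\ $K$-isoperimetric whenever $p=o(n^{-1/2-\varepsilon})$.

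	For the triangular model, we give a short proof based on Gersten's weight test \cite{Gersten}. If a connected subgraph of $I(X)$ with $j$ faces contains two independent cycles, then these $j$ relators involve at most $2j-1$ generators. For fixed $j$, the expected number of such sets of relators is $O(n^{2j-1}p^j)=O(1/n)$. So, a.a.s.,
	\begin{equation} \label{eq:unicyclic}
		\text{every connected subgraph of $I(X)$ with at most $100$ nodes has at most one cycle.}
	\end{equation}

	The link of the unique vertex of $X$ has no loop, since the relators are cyclically reduced. Call a corner \emph{special} if it belongs to a cycle of length at most $7$ in the link, and call a face special if it has a special corner. By \eqref{eq:unicyclic}, such a cycle corresponds to a cycle of $I(X)$, and a face has at most one special corner. Assign the angle $\pi$ to the special corners, the angle $0$ to the other corners of special faces, and the angle $\pi/4$ to all the remaining corners.

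	Every cycle of the link has total angle at least $2\pi$. This is immediate if it has no corner of angle $0$. If it has one, then by \eqref{eq:unicyclic} its length exceeds $22$, and the $22$ consecutive corners starting at this one meet at most $7$ special faces. At least $8$ of these corners thus have angle at least $\pi/4$.

	Consider a disc diagram with the least number of faces bounded by a given path of length $m$. It is reduced, so the corners around an interior vertex form a closed walk without backtracking in the link, and their angles add up to at least $2\pi$. The special faces have curvature $0$, the other faces have curvature $-\pi/4$, and each boundary vertex has curvature at most $\pi$. By the Gauss--Bonnet formula, there are at most $4m$ non-special faces. By \eqref{eq:unicyclic} again, the side opposite to a special corner lies either on the boundary or on a non-special face. So there are at most $13m$ special faces, and we can take $K=17$.
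\end{proof}

We now recall the local description of the collapsing process; compare \cite{ALLM,LP}. Let $T$ be the random tree whose root is an edge, in which each edge has a Poisson number of child faces, with mean $c$, and each face has two child edges. Let $T'$ be the tree whose root is a face carrying three independent copies of $T$. It is standard that, for every fixed radius, the empirical distribution of the balls of $I(X)$ around the edges converges in probability to the law of the ball around the root of $T$. The same holds for the faces, with $T'$ instead of $T$.

Let $W_0$ be the set of all faces, and let $W_{k+1}$ be obtained from $W_k$ by removing all the faces with an edge of degree one in $W_k$. Whether a face belongs to $W_k$ depends only on a ball of bounded radius around it. The same sets are defined in $T$ and $T'$, where they decrease to the largest core.

Every edge of these trees is said to be \emph{supported to depth $0$}. An edge is \emph{supported to depth $k+1$} if it has a child face whose two child edges are supported to depth $k$. It is \emph{supported} if it is supported to every depth. The probability $q_k$ of being supported to depth $k$ satisfies
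\[
	q_0=1,\qquad q_{k+1}=1-e^{-cq_k^2},
\]
so it decreases to $q$. The number of child faces of an edge whose two child edges are supported is a Poisson variable with mean
\[
	\mu:=cq^2.
\]
The root of $T$ lies on the core if and only if this number is at least two. The root of $T'$ belongs to the core if and only if its three edges are supported.

Denote by $E_k$ the number of edges of $W_k\subset X$, and by $E_k'$ the number of those of degree one. Letting first $n\to\infty$ and then $k\to\infty$, we obtain the following limits in probability:
\begin{equation} \label{eq:limits}
	\frac{\abs{W_k}}N\to\frac{cq^3}3,\qquad \frac{E_k}N\to1-(1-q)(1+\mu),\qquad \frac{E'_k}N\to0.
\end{equation}

\section{Stability of the core} \label{se:stability}

In this section, we assume that $c>\gamma_2$ and we prove the following result.

\begin{proposition} \label{pr:stability}
	For every $\eta>0$, there is an $\varepsilon>0$ such that the following holds for every sufficiently large fixed $k$. A.a.s., every set $B$ of at most $\varepsilon N$ faces satisfies
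	\[
		\abs{\core(W_k-B)}\geq\abs{W_k}-\eta N.
	\]
\end{proposition}

The removal of $B$ triggers a sequence of collapses. We will show that a long sequence must often use edges of degree at least three (Lemma \ref{le:cluster}), and that it cannot do so (Lemma \ref{le:cascade}).

\begin{definition}
	Let $W$ be a set of faces. An edge is \emph{thin} if it has degree two in $W$, and \emph{thick} if it has degree at least three. An \emph{$(L,\zeta)$-cluster} of $W$ is a tree whose nodes are between $L$ and $3L$ distinct faces of $W$, in which each arc is labelled by an edge common to the two faces it joins, and at most $\zeta L$ arcs are labelled by thick edges.
\end{definition}

\begin{lemma} \label{le:cluster}
	There is a $\zeta>0$ such that the probability that the root of $T'$ belongs to an $(L,\zeta)$-cluster of the core tends to $0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
	Condition on the root being in the core. Its component in the core is a branching process, in which an edge has $d\geq1$ child faces with probability
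	\[
		\alpha_d=\frac{\mu^d}{d!\,(e^\mu-1)}.
	\]
	The number $\mu$ is the largest solution of $\mu/(1-e^{-\mu})^2=c$. The derivative of the left-hand side has the sign of $e^\mu-1-2\mu$, which changes only once. Since $c>\gamma_2$, it is positive at $\mu$. That is, $2\alpha_1<1$.

	Call \emph{block} a maximal set of faces of the core connected through thin edges. Blocks are almost surely finite, since $2\alpha_1<1$. For $x>1$ and $0<z<1$, consider
	\[
		S:=\sum_U x^{\abs U}z^{b(U)-1},
	\]
	where $U$ runs over the finite connected unions of blocks containing the root, and $b(U)$ is the number of blocks of $U$. Below a face of $U$, the set $U$ must contain the child of each thin edge, and it may contain any subset of the children of each thick edge. So we introduce
	\[
		\psi(g):=\alpha_1g+\sum_{d\geq2}\alpha_d(1+zg)^d.
	\]
	The expectation of the analogous sum below a face other than the root is the increasing limit of the iterates of $g\mapsto x\psi(g)^2$ starting at $g=0$.

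	For $x=1$ and $z=0$, this map is $g\mapsto(\alpha_1g+1-\alpha_1)^2$. It fixes $1$ with derivative $2\alpha_1<1$, so it sends some $g_*>1$ strictly below $g_*$. By continuity, we can fix $x>1$ and $0<z<1$ with $x\psi(g_*)^2\leq g_*$. All the iterates are then at most $g_*$, and $\mathbb E(S)\leq x\psi(g_*)^3<\infty$.

	An $(L,\zeta)$-cluster meets at most $\zeta L+1$ blocks. If it contains the root, then $S\geq(xz^\zeta)^L$. Choose $\zeta>0$ with $xz^\zeta>1$ and apply Markov's inequality.
\end{proof}

\begin{definition}
	A \emph{cascade} is a sequence of distinct faces $\sigma_1,\dots,\sigma_m$ of $X$, some of which are called \emph{seeds}. Every other face $\sigma_i$ comes with an \emph{attaching edge} $e_i$, which carries exactly one side of $\sigma_i$, at least one side of an earlier face, and no side of a later face. The face $\sigma_i$ is a \emph{merge} if $e_i$ carries at least two sides of earlier faces.
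\end{definition}

Notice that the attaching edges of a cascade are pairwise distinct.

\begin{lemma} \label{le:cascade}
	Let $\zeta>0$. For every sufficiently small $\eta>0$, there is an $\varepsilon>0$ such that a.a.s.\ every cascade with $m=\lfloor\eta N\rfloor$ faces and at most $\varepsilon N$ seeds has at most $\zeta m$ merges.
\end{lemma}

\begin{proof}
	Consider a cascade with $m$ faces, $s\leq\varepsilon N$ seeds and more than $\zeta m$ merges. For each face $\sigma_i$ which is not a seed, choose a side of an earlier face lying on $e_i$, and declare this face the parent of $\sigma_i$. We obtain a forest rooted at the seeds, with at most one child on each side of a face.

	Fix once and for all an order on the potential faces and on their sides, and \emph{reveal} the forest in breadth-first order, starting with the seeds. The forest is determined by the set of seeds, by the list of the sides carrying a child (at most $8^m$ possibilities), and by the successive choices of the children (at most $P$ possibilities each). Set $\theta=\sqrt{3\eta}$. We will call \emph{exceptional} some of the children, in such a way that:
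	\begin{enumerate}
		\item an exceptional child is chosen among at most $3\theta P$ possibilities;
		\item if there are $t$ exceptional children, then there are at most $5t+9s$ merges.
	\end{enumerate}

	\smallskip
	\emph{The triangular model.} A child is exceptional if one of its two non-attaching sides lies on an edge of a previously revealed face, or if these two sides lie on the same edge. At most $3m$ generators are involved in the cascade. So the number of possibilities is at most $144mn+24n\leq7\eta P\leq3\theta P$, for $\eta$ small and $n$ large.

	The attaching edge of a merge carries two sides of earlier faces, and it is not the attaching edge of these faces. The one revealed last is thus a seed or an exceptional child. Hence, there are at most $3(t+s)$ merges.

	\smallskip
	\emph{The simplicial model.} Call a vertex \emph{heavy} if it lies on more than $\theta n/2$ faces of the cascade, and \emph{light} otherwise. There are at most $6m/(\theta n)\leq\theta n$ heavy vertices, and a light vertex has at most $\theta n$ neighbours in the cascade. We record the set of heavy vertices beforehand, at the cost of a factor $2^n$. A child is determined by its \emph{apex}, the vertex opposite to its attaching edge. It is exceptional if its apex is heavy, or if its apex is joined to a light endpoint of the attaching edge by an edge of a previously revealed face. This gives (1).

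	As in the triangular model, there are at most $3(t+s)$ merges whose attaching edge has two light endpoints. To count the other merges, let $w(e)$ be the number of heavy endpoints of an edge $e$. If $\sigma_j$ is not a seed, the sum of $w$ over its two non-attaching edges is $w(e_j)$ when its apex is light, and $w(e_j)+2$ when its apex is heavy. For a seed, the sum of $w$ over its three edges is at most $6$. Let $d_i\geq1$ be the number of faces earlier than $\sigma_i$ which contain $e_i$. As $e_i$ is not the attaching edge of these faces, we get
	\[
		\sum_i d_i\,w(e_i)\leq\sum_j w(e_j)+2t+6s.
	\]
	Hence, at most $2t+6s$ indices $i$ satisfy both $d_i\geq2$ and $w(e_i)\geq1$. This gives (2).

	\smallskip
	Now, given $\eta$, choose $\varepsilon\in(0,1)$ so small that, for $n$ large, $\varepsilon N\leq\zeta m/18$ and $(ec/\varepsilon)^{\varepsilon N}\leq2^m$. By (2), we have $t\geq\zeta m/10$. The expected number of sets of at most $\varepsilon N$ faces of $X$ is at most
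	\[
		\sum_{s\leq\varepsilon N}\frac{(cN)^s}{s!}\leq\Big(\frac{ec}\varepsilon\Big)^{\varepsilon N}\leq2^m.
	\]
	There are at most $2^m$ ways to decide which children are exceptional, and in the simplicial model $2^n\leq2^m$ for $n$ large. Distinct faces are present independently, and $Pp\leq2c$ for $n$ large. Therefore, if $3\theta<1$, the probability that such a cascade exists is at most
	\[
		2^m\cdot2^m\cdot2^m\cdot8^m\cdot(2c)^m\,(3\theta)^{\zeta m/10}=\big(128\,c\,(3\theta)^{\zeta/10}\big)^m.
	\]
	This tends to $0$ as soon as $\eta$ is small enough in terms of $c$ and $\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:stability}]
	Let $\zeta$ be given by Lemma \ref{le:cluster}. We may assume that $\eta$ is small enough for Lemma \ref{le:cascade} to apply with $\zeta/12$ in place of $\zeta$. Denote by $\varepsilon_1$ the constant it provides.

	Lying in an $(L,\zeta)$-cluster of $W_k$ is a local property, and on any fixed ball of $T'$ the set $W_k$ eventually agrees with the core. So Lemma \ref{le:cluster} gives an integer $L$ such that, for every large $k$, a.a.s.
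	\begin{equation} \label{eq:few}
		\text{at most $\eta N/5$ faces lie in $(L,\zeta)$-clusters of $W_k$.}
	\end{equation}
	Set $\varepsilon=\min\{\varepsilon_1/2,\eta/(10L)\}$. By \eqref{eq:limits}, for every large $k$, we also have $E_k'\leq\varepsilon N$ a.a.s.

	Suppose that the conclusion fails for some set $B$. Remove from $W_k$ the faces of $B$. Then remove, one at a time, faces $\sigma_i$ having an edge $e_i$ of degree one in the remaining set. Stop when $m=\lfloor\eta N\rfloor$ faces have been removed in total. Take as seeds the faces of $B\cap W_k$ and the faces $\sigma_i$ for which $e_i$ already has degree one in $W_k$. This is a cascade with at most $2\varepsilon N$ seeds. A face $\sigma_i$ which is not a seed is a merge exactly when $e_i$ is thick in $W_k$. By Lemma \ref{le:cascade}, there are at most $\zeta m/12$ merges.

	Consider the forest associated with the cascade as above, and label the arc from $\sigma_i$ to its parent by $e_i$. As long as possible, cut off a minimal subtree which consists of a face and all its remaining descendants and has at least $L$ faces. Since a face has at most three children, each of these subtrees has at most $3L$ faces. Fewer than $L$ faces are left over for each seed, that is, at most $2\varepsilon NL\leq\eta N/5$ in total.

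	At most $m/(12L)$ of the subtrees have more than $\zeta L$ arcs labelled by thick edges, and together they contain at most $m/4$ faces. All the other subtrees are $(L,\zeta)$-clusters of $W_k$. They contain at least $3m/4-\eta N/5$ faces, which contradicts \eqref{eq:few} for $n$ large.
\end{proof}

\section{Proof of the main theorems} \label{se:proof}

Let $G=\pi_1(X)$. The following three propositions together prove Theorems \ref{th:main} and \ref{th:triangular}. Recall that a finitely generated subgroup of a virtually free group is virtually free, and so cannot have exactly one end.

\begin{proposition} \label{pr:oneend}
	Let $c>\gamma_2$ and $\eta>0$. For every sufficiently large fixed $k$, a.a.s.\ there is a set $Z\subset W_k$ such that:
	\begin{enumerate}
		\item $\abs{W_k-Z}\leq\eta N$;
		\item the complex $\hat Z$ has at most $\eta N$ vertices;
		\item the image in $G$ of the fundamental group of each component of $\hat Z$ has exactly one end.
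	\end{enumerate}
	In particular, a.a.s.\ $G$ contains a finitely generated subgroup with exactly one end.
\end{proposition}

\begin{proof}
	Let $K$ be given by Proposition \ref{pr:isoperimetric}, $\ell$ by Theorem \ref{th:general}, and $\varepsilon\leq\eta$ by Proposition \ref{pr:stability}. By local convergence, there is a $\Delta$ such that, a.a.s., the ball of radius $2\ell+2$ around all but $\varepsilon N/4$ faces contains at most $\Delta$ faces. Choose $M\geq6c\Delta/\varepsilon$, which determines $R$. By local convergence again, a.a.s.\ the ball of radius $R$ around all but $\varepsilon N/4$ faces is a tree.

	Let $Z_0$ be the set of faces of $W_k$ satisfying both conditions, and let $B$ and $Z$ be given by Theorem \ref{th:general}. Since $f\leq cN$ a.a.s., both $\abs B$ and the number of vertices of $\hat Z$ are at most $\varepsilon N/2$. This gives (2) and (3). Moreover, $Z$ is the largest core of a set obtained by removing at most $\varepsilon N$ faces from $W_k$. So (1) follows from Proposition \ref{pr:stability}.

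	Finally, if $\eta<cq^3/3$, then $Z$ is nonempty by \eqref{eq:limits}.
\end{proof}

\begin{proposition} \label{pr:rank}
	If $c\neq\gamma_2$, then $r(G)/N$ converges in probability to $\rho(c)$.
\end{proposition}

\begin{proof}
	Each face outside $W_k$ is removed by an elementary collapse, together with one of its edges. So $X$ collapses onto the complex $X_k$ formed by its vertices, by $W_k$, and by
	\[
		t_k:=N-(f-\abs{W_k})-E_k
	\]
	further edges, which lie on no face. By \eqref{eq:limits}, letting $n\to\infty$ and then $k\to\infty$, we have
	\begin{equation} \label{eq:tk}
		\frac{t_k}N\to(1-q)(1+\mu)-\frac c3(1-q^3)=\rho(c).
	\end{equation}
	Those of the $t_k$ edges which lie outside a spanning tree of $X_k$ form a basis of a free factor of $G$. Hence, $r(G)\geq t_k-o(N)$.

	If $c<\gamma_2$, then $r(G)\leq\dim H^1(X_k;\R)\leq t_k+E_k$, and $E_k/N\to0$ by \eqref{eq:limits}. The result follows in this case.

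	Suppose that $c>\gamma_2$. Fix $\eta>0$ and let $Z$ be given by Proposition \ref{pr:oneend}. Write the Grushko decomposition $G=G_1*\cdots*G_s*F_r$. A one-ended group is neither infinite cyclic nor a nontrivial free product. By the Kurosh subgroup theorem, every one-ended subgroup of $G$ is therefore conjugate into some $G_i$, and is killed by the projection $G\to F_r$. Thus, the homomorphisms $F_r\to\R$ define an $r$-dimensional subspace of $H^1(X_k;\R)$ whose pullback to $\hat Z$ vanishes.

	It follows that $r\leq\dim V$, where $V$ is the space of real $1$-cocycles of $X_k$ whose pullback to $\hat Z$ is a coboundary. An element of $V$ is determined by a function on the vertices of $\hat Z$, by its values on the at most $3\eta N$ edges of $W_k$ outside $Z$, and by its values on the $t_k$ remaining edges. So
	\[
		r(G)\leq t_k+4\eta N.
	\]
	Since $\eta$ is arbitrary, we conclude by \eqref{eq:tk}.
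\end{proof}

It remains to prove the analogue of the first half of Theorem \ref{th:Newman} for random groups.

\begin{proposition}
	In the triangular model with $c<\gamma_2$, the group $G$ is a.a.s.\ free.
\end{proposition}

\begin{proof}
	It suffices to show that the largest core of $X$ is a.a.s.\ empty, since $X$ then collapses onto a graph.

	Consider first the relators involving three distinct generators. Each triple of generators carries $48$ words, and a.a.s.\ no triple carries two relators. The triples carrying a relator form a binomial random $3$-uniform hypergraph on $n$ vertices, with edge probability $(2c+o(1))/n^2$. By a theorem of Molloy \cite{Molloy}, the threshold for the existence of a nonempty subhypergraph of minimum degree at least two is $2\gamma_2/n^2$. So, a.a.s., these relators contain no nonempty core.

	The other relators are independent of the previous ones, and their expected number is bounded. A.a.s., they involve pairwise disjoint sets of generators, and each of them contains some generator $b$ exactly once. Condition on these relators and fix $k$. The ball of radius $2k$ around $b$ in the incidence graph of the previous relators converges in law to the corresponding ball of $T$, and a.a.s.\ it contains no other generator of the conditioned relators. If the relator containing $b$ lies in a core, then $b$ is supported to depth $k$ in this ball. This has probability at most $q_k+o(1)$, and $q_k\to0$ since $c<\gamma_2$. Hence, a.a.s.\ none of these relators lies in a core, and the largest core of $X$ is empty.
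\end{proof}

\begin{thebibliography}{CCFK12}

\bibitem[A\L\'S15]{ALS}
S.~Antoniuk, T.~\L uczak, and J.~\'Swi\k{a}tkowski.
\newblock Random triangular groups at density $1/3$.
\newblock {\em Compos. Math.}, 151:167--178, 2015.

\bibitem[AL15]{AL1}
L.~Aronshtam and N.~Linial.
\newblock When does the top homology of a random simplicial complex vanish?
\newblock {\em Random Structures Algorithms}, 46:26--35, 2015.

\bibitem[AL16]{AL2}
L.~Aronshtam and N.~Linial.
\newblock The threshold for $d$-collapsibility in random complexes.
\newblock {\em Random Structures Algorithms}, 48:260--269, 2016.

\bibitem[AL\L M13]{ALLM}
L.~Aronshtam, N.~Linial, T.~\L uczak, and R.~Meshulam.
\newblock Collapsibility and vanishing of top homology in random simplicial complexes.
\newblock {\em Discrete Comput. Geom.}, 49:317--334, 2013.

\bibitem[BHK11]{BHK}
E.~Babson, C.~Hoffman, and M.~Kahle.
\newblock The fundamental group of random 2-complexes.
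\newblock {\em J. Amer. Math. Soc.}, 24:1--28, 2011.

\bibitem[BGS24]{BGS}
F.~Balacheff, T.~Gil Moreno de Mora Sard\`a, and S.~Sabourau.
\newblock Complete 3-manifolds of positive scalar curvature with quadratic decay.
\newblock arXiv:2407.07198, 2024.

\bibitem[BB97]{BB}
M.~Bestvina and N.~Brady.
\newblock Morse theory and finiteness properties of groups.
\newblock {\em Invent. Math.}, 129:445--470, 1997.

\bibitem[BMM03]{BMM}
N.~Brady, J.~McCammond, and J.~Meier.
\newblock Local-to-asymptotic topology for cocompact CAT(0) complexes.
\newblock {\em Topology Appl.}, 131:177--188, 2003.

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer-Verlag, Berlin, 1999.

\bibitem[CCFK12]{CCFK}
D.~Cohen, A.~Costa, M.~Farber, and T.~Kappeler.
\newblock Topology of random 2-complexes.
\newblock {\em Discrete Comput. Geom.}, 47:117--149, 2012.

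\bibitem[CF15a]{CF1}
A.~Costa and M.~Farber.
\newblock The asphericity of random 2-dimensional complexes.
\newblock {\em Random Structures Algorithms}, 46:261--273, 2015.

\bibitem[CF15b]{CF2}
A.~Costa and M.~Farber.
\newblock Geometry and topology of random 2-complexes.
\newblock {\em Israel J. Math.}, 209:883--927, 2015.

\bibitem[Ger87]{Gersten}
S.~M. Gersten.
\newblock Reducible diagrams and equations over groups.
\newblock In {\em Essays in group theory}, pages 15--73. Springer, New York, 1987.

\bibitem[GL83]{GL}
M.~Gromov and H.~B. Lawson, Jr.
\newblock Positive scalar curvature and the Dirac operator on complete Riemannian manifolds.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 58:83--196, 1983.

\bibitem[HKP21]{HKP}
C.~Hoffman, M.~Kahle, and E.~Paquette.
\newblock Spectral gaps of random graphs and applications.
\newblock {\em Int. Math. Res. Not.}, 2021(11):8353--8404, 2021.

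\bibitem[LM06]{LM}
N.~Linial and R.~Meshulam.
\newblock Homological connectivity of random 2-complexes.
\newblock {\em Combinatorica}, 26:475--487, 2006.

\bibitem[LP16]{LP}
N.~Linial and Y.~Peled.
\newblock On the phase transition in random simplicial complexes.
\newblock {\em Ann. of Math. (2)}, 184:745--773, 2016.

\bibitem[Mol05]{Molloy}
M.~Molloy.
\newblock Cores in random hypergraphs and Boolean formulas.
\newblock {\em Random Structures Algorithms}, 27:124--135, 2005.

\bibitem[New20]{Newman}
A.~Newman.
\newblock Freeness of the random fundamental group.
\newblock {\em J. Topol. Anal.}, 12:29--35, 2020.

\bibitem[RW10]{RW}
M.~Ramachandran and J.~Wolfson.
\newblock Fill radius and the fundamental group.
\newblock {\em J. Topol. Anal.}, 2:99--107, 2010.

\bibitem[Sta99]{Stallings}
J.~R. Stallings.
\newblock Whitehead graphs on handlebodies.
\newblock In {\em Geometric group theory down under}, pages 317--330. de Gruyter, Berlin, 1999.

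\bibitem[\.Zuk03]{Zuk}
A.~\.Zuk.
\newblock Property (T) and Kazhdan constants for discrete groups.
\newblock {\em Geom. Funct. Anal.}, 13:643--670, 2003.

\end{thebibliography}

\end{document}
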